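# Weak cosmic censorship in Brans-Dicke collapse: the threshold ω = −3/2

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine for which couplings weak cosmic censorship holds in the spherical collapse of a massless scalar field in Brans-Dicke theory. The data are given on an outgoing light cone and may be arbitrarily large.

For every $\omega>-3/2$, generic data in a Hölder space $C^{1,\alpha}$, with $\alpha>0$ small, have a complete future null infinity. The main step is a power-law lower bound for the blueshift at any first central singularity formed from smooth data.

For every $\omega<-3/2$, censorship fails on an open set in the same space. The Jordan-frame apparent horizon shrinks to a visible singularity, and a Cauchy horizon extends to null infinity.

## 1 Introduction

Brans-Dicke theory [1] replaces the gravitational constant by a field $1/\phi$. With a massless matter field $\Phi$, its Lagrangian is

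$$\mathcal L=\frac1{16\pi}\Big(\phi R_J-\frac\omega\phi\, g_J(\nabla\phi,\nabla\phi)\Big)-\frac12 g_J(\nabla\Phi,\nabla\Phi),$$

where $g_J$ is the Jordan metric. The equation for $\phi$ degenerates at $\omega=-3/2$.

Hwang and Yeom [2] evolved pulses of $\Phi$ numerically on both sides of this value. In their runs above it, black holes formed. At $\omega=-1.6$ they saw the apparent horizon contract to a singularity and leave a Cauchy horizon. Simulations cannot decide whether either behavior is generic. Other studies concern black hole formation [3], critical collapse and the equivalent sigma model [4, 5], and self-similar naked singularities [6].

In general relativity, Christodoulou constructed naked singularities for a real scalar field and proved that they are non-generic [7, 8]. Liu and Li gave another proof of the instability [9], and An and Tan proved censorship for a charged scalar field [10]. These censorship theorems concern fields with values in a linear space, and they use scale-critical topologies of bounded variation type. Cicortas obtained censorship in $C^k$ in $2+1$ dimensions, where a mass gap forces a definite rate of blueshift [11]. The topology matters, since some of Christodoulou's nonsmooth singularities are stable in a localized Hölder class [12].

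To our knowledge, no censorship theorem is known for Brans-Dicke collapse with scalar matter. We prove one for all $\omega>-3/2$, in a topology above the scaling regularity, and show that it is false for all $\omega<-3/2$.

We follow Christodoulou's strategy of using blueshift to produce trapped spheres. The difficulty is that $(\phi,\Phi)$ takes values in a curved space and obeys an energy-supercritical wave map equation. We must exclude a small, long-lived lump at the center that becomes singular without much blueshift. We do so by showing that a lump which does not radiate is nearly static, and that a nearly static lump has almost no mass. This reasoning is modeled on the channel-of-energy method of Duyckaerts, Kenig and Merle [13].

Section 2 sets up the equations and data. Section 3 states the results and collects basic estimates. Section 4 treats the two ranges of $\omega$, and Section 5 discusses the scope of the results. Appendix A contains the local theory.

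## 2 Model for Brans-Dicke collapse

### 2.1 The Einstein frame

Put $g=\phi g_J$ and $X=(\log\phi,\Phi)$. The field equations become the Einstein-wave map system (compare [4, 5])

$$\mathrm{Ric}_{\mu\nu}=2H(\partial_\mu X,\partial_\nu X),\qquad D^\mu\partial_\mu X=0,\qquad H=\frac{2\omega+3}4(d\log\phi)^2+\frac{4\pi}\phi d\Phi^2 .$$

For $\omega>-3/2$, the metric $H$ is that of a complete hyperbolic plane. Its curvature tensor $\mathcal R$ satisfies $|\mathcal R(a,b)c|\le\Lambda|a||b||c|$, with $\Lambda=1/(2\omega+3)$. For $\omega<-3/2$, $H$ is Lorentzian. Unless stated otherwise, inner products refer to $H$, and vectors along $X$ are differentiated covariantly.

### 2.2 Equations in double-null coordinates

Write $g=-\Omega^2du\,dv+r^2d\mathbb S^2$. Define the mass $m$ and the ratio $\mu=2m/r$ by $1-\mu=-4r_ur_v/\Omega^2$. Where $r_u<0<r_v$, put

$$K=\frac1{1-\mu},\qquad k=K-1,\qquad \kappa=Kr_v,\qquad \gamma=K|r_u|,$$

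$$L=\frac r{r_v}\partial_v,\qquad N=\frac r{r_u}\partial_u,\qquad \theta=LX,\qquad \zeta=NX .$$

Thus $L$ and $N$ differentiate with respect to $\log r$ along outgoing and ingoing rays, and $\Omega^2=4\kappa|r_u|$. The field equations are

$$r_{uv}=\frac{k\,r_ur_v}r,\qquad D_u(rX_v)=-r_vX_u,\qquad D_v(rX_u)=-r_uX_v,\tag1$$

$$L\log K=|\theta|^2-k,\qquad N\log K=|\zeta|^2-k .\tag2$$

They imply

$$2m_v=\frac{|rX_v|^2}\kappa,\quad 2m_u=-\frac{|rX_u|^2}\gamma,\quad L\log\gamma=|\theta|^2,\quad N\log\kappa=|\zeta|^2,\quad (rr_v)_u=\kappa r_u,\tag3$$

$$N\theta=-k\theta-\zeta,\qquad L\zeta=-k\zeta-\theta,\qquad [N,L]=(1-k)(L-N).\tag4$$

Define

$$P=L\theta+\theta,\qquad \sigma=P+k\theta,\qquad d=\theta-\zeta .$$

Substituting (2) and (4) into $NL\theta=LN\theta+(1-k)(L-N)\theta+\mathcal R(\zeta,\theta)\theta$ gives

$$NP=(1-2k)P+3k\theta-K|\theta|^2\theta+\mathcal R(\zeta,\theta)\theta,\tag5$$

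$$Ld=\sigma-kd,\qquad N\sigma=(1-2k)\sigma+kd-K\langle d,2\theta-d\rangle\theta-\mathcal R(d,\theta)\theta .\tag6$$

The pair $(d,\sigma)$ vanishes for static solutions. It is essential that every term in (6) contains $d$ or $\sigma$.

### 2.3 Initial conditions

On the cone $u=0$, prescribe $r=v$ and $X=X_0(v)$ for $v\ge0$, with $m=0$ at the vertex. Label $u$ so that the center is $u=v$. The constraint in (2) can be written

$$L(1/K)=1-(1+|\theta|^2)/K,\tag7$$

so it has a positive solution for every $X_0$.

For $0<\alpha<1$, let $\mathcal D^\alpha$ be the completion of the smooth maps $X_0:[0,\infty)\to\mathbb R^2$ that vanish for large $v$, in the norm

$$\|X_0'\|_{C^\alpha[0,\infty)}+\|vX_0'\|_{L^2}.$$

These data have finite mass, and $\phi\to1$ at infinity. The pulses of [2] belong to the closed subspace with $\phi\equiv1$ on the initial cone.

Let $D(U,V)=\{0\le u\le U,\ u\le v\le V\}$ and $T(V)=D(V,V)$. A *solution* on such a set has $r,rX\in C^{1,\alpha}$ and $r_u<0$, with $r=m=0$ on the center and $r>0$ elsewhere. It is *untrapped* if $r_v>0$. Appendix A proves local existence, continuous dependence and propagation of smoothness. Define

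- $v_*=\sup\{V:\text{ there is an untrapped solution on }T(V)\}$;
- $\mathcal B$, the set of data whose solution has a sphere with $r_v\le0$.

For $\omega>-3/2$, the Raychaudhuri equation shows that such a sphere cannot send signals to infinity. Thus data in $\mathcal B$ form black holes.

Consider the ingoing null geodesic of $g_J$ that starts at $(0,V)$ with $dr/d\tau=-1$. Following [14, 15], we call a datum *censored* if the affine length of this geodesic within the past of null infinity tends to infinity as $V\to\infty$.

## 3 Outcomes of gravitational collapse

### 3.1 Main results

**Theorem 1.** *Let $\omega>-3/2$. There is $\beta\in(0,1)$, depending only on an upper bound for $1/(2\omega+3)$, such that the following hold for $0<\alpha<\beta$.*

1. *The censored data contain a dense $G_\delta$ subset of $\mathcal D^\alpha$.*
2. *Every smooth datum with $v_*<\infty$ is a limit of interior points of $\mathcal B$, obtained by adding smooth pulses to $\Phi$ alone. The smooth data that are not censored are nowhere dense.*

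*Both statements also hold within the subspace where $\phi\equiv1$ on the initial cone.*

**Theorem 2.** *Let $\omega<-3/2$ and $0<\alpha<1$. There is a nonempty open subset of $\mathcal D^\alpha$, containing smooth data of positive mass, in which no datum is censored. For each of these data there is a retarded time $u_0$ with the following properties.*

1. *Every outgoing cone $u<u_0$ reaches infinity. The cone $u=u_0$ contains a Cauchy horizon that extends to infinity.*
2. *For $u<u_0$ close to $u_0$, the cone contains a sphere of the Jordan-frame apparent horizon whose radius tends to zero as $u\to u_0$. For smooth data, a polynomial curvature invariant of $g_J$ is unbounded on these spheres.*

### 3.2 Basic observations

From here through Section 4.2 we assume $\omega>-3/2$. In an untrapped region, (1) and (3) give the following facts.

- The mass is nonnegative and increases outward along both families of rays.
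- The functions $\kappa$ and $r_v$ decrease with $u$, while $\gamma$ and $|r_u|$ increase with $v$.
- In particular, $r_v\le1$ and $r\le v-u$.

The first lemma is a form of the mechanism behind trapped surface formation in [7, 10].

**Lemma 3.** *Let $p$ follow $p_0$ on an untrapped ingoing ray, and put $t=\log(r(p_0)/r(p))$. Comparing vectors by parallel transport,*

$$|rX_v(p)-rX_v(p_0)|\le r_v(p_0)\sqrt{\big(\tfrac12+\log K(p_0)\big)t}\le\kappa(p_0)\sqrt t .$$

*Proof.* By (1), $r_v=r_v(p_0)e^{-B}$, where $B=\int_0^t k$. The left side is therefore at most $r_v(p_0)\int_0^t e^{-B}|\zeta|$. By (2), $|\zeta|^2=k-\partial_t\log K$. Integration by parts, with $k\ge0$ and $\log K\ge0$, gives

$$\int_0^t e^{-2B}|\zeta|^2\le\tfrac12+\log K(p_0).$$

Apply Cauchy-Schwarz. ∎

**Lemma 4.** *Suppose a solution exists on $D(U,V_0)$, with $U<V_0<V$. Then one of the following holds.*

- *It extends to an untrapped solution on $D(U,V)$.*
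- *For some $U'\le U$ there is a solution on $D(U',V)$ that is untrapped for $u<U'$ and has $r_v(U',V)=0$.*

*Proof.* Let $U'\le U$ be the supremum of the retarded times up to which an untrapped solution exists for $v\le V$. On $[0,U')\times[V_0,V]$, the radius is bounded below and $\kappa$ is bounded above. Since $\partial_v\log|r_u|=\mu\kappa/r$, the function $|r_u|$ is bounded above and below.

Lemma 3 bounds $rX_v$, and (1) then bounds $rX_u$. By completeness of $H$, the map $X$ stays in a compact set. By (3), $\kappa$ is bounded below. Hence the solution extends to $u=U'$ by Lemma A.

If $r_v>0$ on that cone, then $U'=U$. Otherwise $\gamma=\kappa|r_u|/r_v$ diverges somewhere on it. Since $\gamma$ increases with $v$, we get $r_v(U',V)=0$. ∎

**Lemma 5** (compare [15])**.** *A datum with $v_*=\infty$, or a datum in $\mathcal B$, is censored.*

*Proof.* Let $M_0$ be the total mass, and put $R=4M_0+1$. For large $V$, the ingoing ray $v=V$ stays untrapped until it reaches $r=R$. This is clear if $v_*=\infty$. For data in $\mathcal B$, the second alternative of Lemma 4 holds, and $r=2m\le2M_0$ at $(U',V)$.

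In the untrapped region $r\ge R$ we have $k\le4M_0/r$, so $r_v\ge e^{-1}$. By Lemma 4, the outgoing cone through any sphere of this region extends to $r=\infty$. Along ingoing rays, $\int|\zeta|^2dr\le4M_0$, and hence

$$\operatorname{dist}\big(X(u,v),X_0(v)\big)\le(4M_0/r)^{1/2}.$$

So $\phi$ lies between positive constants in this region and tends to $1$ at infinity. Affine lengths in the two frames are therefore comparable.

The Einstein-frame affine parameter is $d\tau=\kappa|r_u|\,du/K(0,V)$. By (3), the length down to $r=R$ is at least $(V-R)/K(0,V)$, which tends to infinity. ∎

**Lemma 6.** *There is an absolute constant $K_*$ such that every smooth untrapped solution on a triangle $T(V)$ satisfies $K\le K_*$.*

*Proof.* Suppose the maximum $K_m$ of $K$ is large. Let it be attained at $(u_0,v_2)$, at radius $r_2$. Put $\ell=K_m^{-1/2}$, define $v_1$ by $r(u_0,v_1)=e^{-\ell}r_2$, and let

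$$A(u)=\int_{v_1}^{v_2}|\theta|^2\frac{r_v}r\,dv=\int_{v_1}^{v_2}\frac{|rX_v|^2}{rr_v}\,dv .$$

Integrating (7) gives $1/K_m\ge\ell e^{-\ell-A(u_0)}$. Hence $A(u_0)\ge\frac12\log K_m-1$.

The width $W(u)=r(u,v_2)-r(u,v_1)$ decreases and is at most $\ell r_2$. Consider the times at which $r_2/32\le r(u,v_1)\le r_2/16$. At these times $15\le r(u_0,v)/r(u,v)\le32$ across the shell. Lemma 3 and the monotonicity of $r_v$ give

$$\sqrt{A(u)/15}\ge\sqrt{A(u_0)}-\sqrt{4\ell(1+\log K_m)} .$$

Thus $A(u)\ge2\log K_m$.

On the other hand, (1) gives

$$-W'\ge|r_u(u,v_1)|\int_{v_1}^{v_2}k\frac{r_v}r\,dv .$$

So at one of these times the last integral is at most $32\ell$. At that time (2) gives $A(u)\le\log K_m+32\ell$. This is a contradiction for large $K_m$. ∎

## 4 Censorship and its violation

### 4.1 Blueshift at a first singularity

Fix a smooth datum with $v_*<\infty$. By Lemmas 4 and 6, its solution exists on $\{0\le u\le v\le v_*,\ u<v_*\}$. It is untrapped there, with $K\le K_*$. Also $r(u,v_*)\to0$ as $u\to v_*$.

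**Proposition 7.** *There is $\delta\in(0,1)$, depending only on $\Lambda$, such that*

$$\liminf_{u\to v_*}\frac{\log r_v(u,v_*)}{\log r(u,v_*)}\ge\delta .$$

In this subsection, $C$ and the constants in $\lesssim$ depend only on $\Lambda$. We will choose a small $\eta$ depending on $\Lambda$, and then set $\delta=\eta/(2\cdot10^5K_*)$.

Take a sphere $p=(u,v)$ with $v_*/2\le v\le v_*$. Parametrize its ingoing ray backward by

$$s=\log\frac r{r(p)}\in[0,s_0],\qquad s_0=\log\frac v{r(p)},$$

and put $b(s)=\int_0^sk$. We call $p$ ***$a$-good*** if $b(s)\le a(1+s)$ on $[0,s_0]$.

We only consider $\delta\le a\le1/8$ and $r(p)\le r_\flat$. Here $r_\flat$ is so small, depending on the datum, that

$$\delta s_0\ge1,\qquad e^{-3s_0/4}|P(0,v)|\le\delta^{3/2}.$$

**Lemma 8.** *At an $a$-good sphere,*

$$\mu\le4a,\qquad \int_0^s|\zeta|^2\le Ca(1+s),\qquad |P|\le C(|\theta|+\sqrt a)^3 .$$

*Moreover, there is $a_0=a_0(\Lambda)\le1/8$ with the following property. If $a\le a_0$ and an outgoing segment of length $1/5$ in $\log r$ consists of $a$-good spheres, then $|\theta|\le C\sqrt a$ and $|P|\le Ca^{3/2}$ on it.*

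*Proof.* Monotonicity of $m$ gives $k(s)\ge\mu(p)e^{-s}$. Since $b(1)\le2a$, we get $\mu(p)\le4a$.

By (2), $\int_0^s|\zeta|^2\le b(s)+\log K(s)$. If $s\le s_0-1$, apply this at some $s'\in[s,s+1]$ with $k(s')\le b(s+1)$. Otherwise use $K\le K_*$ and $as_0\ge1$. This proves the second bound.

By (4), $|\theta(s)|\le|\theta(p)|+C\sqrt a(1+s)$. The integrating factor of (5) is $e^{-s+2b}\le2e^{-3s/4}$. Hence, for any $s_1\le s_0$,

$$|P(p)|\le2e^{-3s_1/4}|P(s_1)|+C\int_0^{s_1}e^{-3s/4}\big(k+|\theta|^2+|\zeta||\theta|\big)|\theta|\,ds .\tag8$$

Taking $s_1=s_0$ proves the third bound.

On the outgoing segment we have $k\le8a$, so (2) gives $\int|\theta|^2\,d\log r\lesssim a$. Thus $|\theta|^2\lesssim a$ somewhere on it. As long as $|\theta|\le1$, the identity $L\theta=P-\theta$ gives $\big|L|\theta|^2\big|\lesssim|\theta|^2+a$. Gronwall's inequality and continuity finish the proof when $a_0$ is small. ∎

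The next lemma excludes long-lived lumps.

**Lemma 9.** *Let $\eta$ be sufficiently small, depending on $\Lambda$. Suppose the spheres with $\lambda\le r\le4\lambda$ on some outgoing cone are $\eta$-good. Then, on the ingoing ray through the outermost of them, $m\le\eta\lambda/8$ wherever $r\le\lambda$.*

*Proof.* Put $M=8\eta\lambda$ and $\varepsilon=1/(600K_*)$. Relabel the rays so that the given cone is $u=0$, with $r(0,v)=v$ and $r(u,4\lambda)=4\lambda-u$. Let

$$Q=\{0\le u\le3\lambda,\ \lambda\le v\le4\lambda,\ r\ge\varepsilon M\}.$$

From any point of $Q$, the ingoing ray back to $u=0$ stays in $Q$. So does the outgoing ray forward to $v=4\lambda$.

Lemma 8 gives $m\le M$ on $Q$. Hence, by (1),

$$k\le2K_*M/r,\qquad e^{-2K_*M/r}\le r_v,\,|r_u|\le1 .\tag9$$

For small $\eta$ we have $\int_{\varepsilon M}^{2\lambda}e^{2K_*M/r}dr\le3\lambda$. Therefore each cone with $2\lambda\le u\le3\lambda$ attains every radius in $[\varepsilon M,4\lambda-u]$ within $Q$.

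*Step 1: pointwise bounds.* By (9) and the hypothesis, a sphere of $Q$ satisfies the inequality defining goodness with $a=3K_*M/r$.

Put $A=6K_*/a_0$, and take $\eta$ so small that $AM\le\lambda$. Where $r\ge AM/2$ we have $r_v\ge1/2$. So the radius grows by a factor of at least $8/5$ on any cone that stays in this range for $\lambda\le v\le4\lambda$. It follows that each sphere of $Q$ with $r\ge AM$ lies on an outgoing segment in $Q$ of logarithmic length $1/5$. That segment is $(6K_*M/r)$-good, and Lemma 8 applies to it.

For $\varepsilon M\le r\le AM$, integrate (4) and (5) inward from $r=AM$. The logarithmic length of this interval is bounded, and (2) bounds $\int|\zeta|^2$ on it. We obtain, throughout $Q$,

$$|\theta|\lesssim(M/r)^{1/2},\qquad|\sigma|\lesssim(M/r)^{3/2}.\tag{10}$$

*Step 2: the solution is nearly static on average.* Put $E(u)=|d(u,4\lambda)|$. By (3) and (10), $\int_0^{3\lambda}E^2du\lesssim M$. Hence $\int_0^{3\lambda} E\,du\lesssim\lambda\sqrt\eta$.

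The first equation in (6) gives, along outgoing rays,

$$|d|\lesssim E+\int_r^{4\lambda-u}|\sigma|\frac{dr'}{r'}\lesssim E+(M/r)^{3/2}.\tag{11}$$

In particular $|d|^2\lesssim E^2+(M/r)^{3/2}|d|$. The second equation in (6) then gives, along ingoing rays,

$$|\sigma|\lesssim\frac r\lambda\eta^{3/2}+r\int_r^{v}\Big[\frac M{r'}|d|+\Big(\frac M{r'}\Big)^{1/2}E^2\Big]\frac{dr'}{r'^2}.\tag{12}$$

Let $S(\rho)$ and $J(\rho)$ be the integrals of $|\sigma|$ and $|d|$ with respect to $u$ over $Q\cap\{r=\rho\}$. Put $\bar J(\rho)=\sup_{\rho'\ge\rho}J(\rho')$. By (9), $du$ and $dv$ are comparable on these curves. Integrating (11) and (12) over them gives

$$J(\rho)\lesssim\lambda\sqrt\eta+\int_\rho^{4\lambda}S(\rho')\frac{d\rho'}{\rho'},\qquad S(\rho)\lesssim\rho\eta^{3/2}+\frac M\rho\bar J(\rho)+M\Big(\frac M\rho\Big)^{1/2}.$$

Consequently

$$\bar J(\rho)\lesssim\lambda\sqrt\eta+\int_\rho^{4\lambda}\frac M{\rho'^2}\bar J(\rho')\,d\rho' .$$

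The kernel has integral at most $1/\varepsilon$. Gronwall's inequality gives $\bar J\lesssim\lambda\sqrt\eta$, and hence $S\lesssim\lambda\sqrt\eta$. Together with (10), this yields

$$\int_{\varepsilon M}^{4\lambda}S\,d\rho\lesssim\lambda\int_0^\infty\min\{\sqrt\eta,(M/\rho)^{3/2}\}\,d\rho\lesssim\lambda M\eta^{1/6}.$$

For small $\eta$, some cone with $2\lambda\le u\le3\lambda$ therefore satisfies

$$\int_{\varepsilon M}^{4\lambda-u}|\sigma|\,dr\le\varepsilon M .$$

*Step 3: that cone has little mass.* Since $2m<r$, equation (3) provides a radius $r_0\in[\varepsilon M,2\varepsilon M]$ at which $|\theta|^2\le2K_*$.

We have $L(r\theta)=r(\sigma-k\theta)$, so $\partial_r(r|\theta|)\le|\sigma|$ on the cone. Hence $r|\theta|\le4\sqrt{K_*}\,\varepsilon M$ for $r\ge r_0$. By (3),

$$2m(u,4\lambda)\le r_0+\int_{r_0}^\infty\frac{16K_*\varepsilon^2M^2}{r^2}dr\le18K_*\varepsilon M\le\frac{\eta\lambda}4 .$$

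The mass can only decrease further along the ray $v=4\lambda$. ∎

*Proof of Proposition 7.* Suppose the lower limit is less than $\delta$. Write $\rho(u)=r(u,v_*)$.

*Step 1: a good strip.* The function $-\log r_v(u,v_*)+\delta\log\rho(u)$ is unbounded below. It therefore attains running minima at times $u_1$ arbitrarily close to $v_*$; this is the selection used in Pliss's lemma [16]. Choose one with $r_1=\rho(u_1)\le r_\flat$. At $(u_1,v_*)$ we have $b(s)\le\delta s$, and so $m\le2\delta r_1$.

Label ingoing rays by $x=r(u_1,v)$, and consider the strip $3r_1/4\le x\le r_1$, $u\le u_1$. We have

$$-\partial_u\log r_v=2m\gamma/r^2,$$

and both $m$ and $\gamma$ increase with $v$. Go backward from $u_1$. As long as $r\ge\rho/2$ in the strip, this quantity is at most four times its value on $v=v_*$. It follows that

$$r_v(u,v)\le(\rho/r_1)^{4\delta}r_v(u_1,v),\qquad \rho-r\le\tfrac14r_1(\rho/r_1)^{4\delta}\le\tfrac14\rho .$$

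By continuity these bounds hold back to $u=0$. Thus the strip lies in $v\ge3v_*/4$, and its spheres on $u=u_1$ are $4\delta$-good.

*Step 2: descent through all scales.* Put

$$\lambda_j=2^{-j}r_1/40000,\qquad x_0=3r_1/4,\qquad x_{j+1}=x_j+6\sqrt{\lambda_jr_1}.$$

Then $x_j<7r_1/8$ for all $j$. We claim that every sphere with $u\ge u_1$, $x_j\le x\le r_1$ and $r\ge\lambda_j$ is $\eta$-good.

For $j=0$, the contribution to $b$ after $u_1$ is at most $4K_*\delta r_1/\lambda_0$. The claim follows from the choice of $\delta$.

Assume the claim for $j$. On the spheres it covers,

$$\partial_xr\ge e^{-\eta}(\lambda_j/r_1)^\eta\ge\tfrac12\sqrt{\lambda_j/r_1}.$$

Take a ray with $x\ge x_{j+1}$, and the outgoing cone that meets it at $r=4\lambda_j$. On this cone the radius drops to $\lambda_j$ before $x$ falls below $x_j$. So Lemma 9 applies. It gives $\mu\le\eta/2$, and hence $k\le\eta$, for $\lambda_{j+1}\le r\le\lambda_j$ on the ray. This proves the claim for $j+1$.

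*Step 3: regularity.* Let $v_a<v_*$ be the ray $x=7r_1/8$. All spheres with $v_a\le u<v\le v_*$ are $\eta$-good. By Lemma 8, they satisfy $k\le8\eta$ and $|\theta|\le C\sqrt\eta$.

For $U<v_*$, let $G$ be the supremum of $|\theta|/\sqrt r$ over those with $u\le U$. It is finite by smoothness. On the cone $u=v_a$ we have $|P|\le C_1\sqrt r$ for some finite $C_1$. Apply (8) back to this cone, using $|\theta(s)|\le G\sqrt{r(p)}\,e^{s/2}$. The result is

$$|P|\le(2C_1+C\eta G)\sqrt r .$$

Integrating $L(r\theta)=rP$ from the center gives $G\le2C_1+C\eta G$. For small $\eta$ we conclude that $\theta$ and $P$ are $O(\sqrt r)$, uniformly as $U\to v_*$.

By (4), also $\zeta=O(\sqrt r)$, so $X$ stays in a compact set. In coordinates, with $\Gamma$ the Christoffel symbols of $H$,

$$\partial_r^2(rX)=\frac{P-\Gamma(\theta,\theta)}r=O(r^{-1/2})$$

along outgoing cones. Thus $rX$, as a function of $r$, is bounded in $C^{1,1/2}$ on cones whose length up to $v=v_*$ tends to zero.

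Choose a sufficiently late cone and extend the solution up to that cone slightly past $v_*$. Reparametrize the cone by $r$ and apply Lemma A(i). This produces an untrapped solution on $T(V)$ with $V>v_*$, a contradiction. ∎

### 4.2 Instability and genericity

Put $\beta=\delta/25$. Fix a nonzero $F\in C_c^\infty(0,1)$, and define

$$X^h=X_0+h^{1+\beta}F\Big(\frac{v-v_*}h\Big)\partial_\Phi .$$

For $\alpha<\beta$, we have $\|X^h-X_0\|_{\mathcal D^\alpha}=O(h^{\beta-\alpha})$.

**Proposition 10.** *For all small $h$, the datum $X^h$ is an interior point of $\mathcal B$.*

*Proof.* Constants may now depend on $X_0$ and $F$, but not on $h$. Put $\rho=h^{1/6}$ and $I=[v_*,v_*+h]$.

Since $X^h=X_0$ on $[0,v_*]$, Proposition 7 and Lemma A provide a time $U<v_*$ and a neighborhood $\mathcal U$ of $X^h$ with the following property. Each datum in $\mathcal U$ has an untrapped solution on $D(U,v_*)$. Its ray $v=v_*$ passes $r=h$, satisfies $K\le2K_*$, and has $r_v\le\rho^{\delta/2}$ at $r=\rho$.

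Choose an orthonormal frame parallel along the initial cone. Since $F'$ is nonzero and has mean zero, we may shrink $\mathcal U$ so that $\theta(0,\cdot)$ is bounded on $I$ and

$$\inf_{c\in\mathbb R^2}\frac1h\int_I|\theta(0,v)-c|^2dv\ge C^{-1}h^{2\beta}.\tag{13}$$

Suppose some datum in $\mathcal U$ is not in $\mathcal B$. By Lemma 4, its solution is untrapped on $D(U,v_*+h)$. This is an open condition, so we may take the datum to be smooth.

Relabel $u$ so that $r(u,v_*)=v_*-u$. Put $u_1=v_*-\rho$, $u_2=v_*-h$, $Y=rX_v$ and $\bar Y=rX_u$.

*Down to radius $\rho$.* On $[0,u_1]\times I$ we have $r\ge\rho$, $r_v\le1$ and $\kappa\le C$. Lemma 3 gives $|Y|\le C/\rho$. Then (1) gives

$$|r_u|=1+O(h/\rho),\qquad|D_v\bar Y|\le C\rho^{-2}.$$

The mass bound gives $\int_0^{u_1}|\bar Y|^2du\le C$ on $v=v_*$, and hence on every ray of the strip. By (3),

$$\log\kappa=\log K(0,v)-\int_0^u\frac{|\bar Y|^2}{r|r_u|}du',\qquad rr_v=v-\int_0^u\kappa|r_u|\,du' .$$

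As $v$ ranges over $I$, both quantities therefore vary by $O(h\rho^{-3})$. It follows that $r_v/r$ varies by $O(h\rho^{-5})$, and that

$$\kappa(u_1,v)\le C\rho^{\delta/2}\qquad(v\in I).\tag{14}$$

Extend the frame $e_a$ by parallel transport along ingoing rays. Since $D_uD_ve_a=\mathcal R(X_u,X_v)e_a$, we have $|D_ve_a|\le C\rho^{-3}$. So the components of $\bar Y$ vary over $I$ by $O(h\rho^{-3})$ in $L^2(du)$. In this frame, (1) integrates to

$$Y(u_1,v)=\theta(0,v)-\int_0^{u_1}\frac{r_v}r\bar Y\,du=\theta(0,v)-c+O(h\rho^{-5}),$$

with $c$ independent of $v$. The error is $O(\rho)$.

*Down to radius $h$.* By Lemma 3 and (14), $Y$ changes between $u_1$ and $u_2$ by at most $C\rho^{\delta/2}\sqrt{\log(1/\rho)}$. Hence

$$Y(u_2,v)=\theta(0,v)-c+O(\rho^{\delta/4}).$$

The sphere $(u_2,v_*+h)$ is untrapped and has radius at most $2h$. By (3), (14) and the monotonicity of $\kappa$,

$$2h>2m(u_2,v_*+h)\ge C^{-1}\rho^{-\delta/2}\int_I|Y(u_2,v)|^2dv .$$

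Therefore

$$\frac1h\int_I|\theta(0,v)-c|^2dv\le C\rho^{\delta/2}=Ch^{\delta/12}.$$

Since $2\beta<\delta/12$, this contradicts (13) for small $h$. ∎

*Proof of Theorem 1.* Proposition 10 gives the first assertion of part 2. By Lemma 5, a smooth datum that is not censored has $v_*<\infty$ and lies outside $\mathcal B$. It therefore lies on the boundary of the open set $\operatorname{int}\mathcal B$, and this boundary is nowhere dense.

For $n\in\mathbb N$, let $\mathcal G_n$ be the union of $\operatorname{int}\mathcal B$ and the set of data with an untrapped solution on $T(n)$. It is open by Lemma A. Its closure contains every smooth datum, so it is dense. By Baire's theorem, $\bigcap_n\mathcal G_n$ is a dense $G_\delta$. Each of its elements lies in $\mathcal B$ or has $v_*=\infty$, and so is censored.

The perturbations leave $\phi$ unchanged. Hence the same proof applies in the subspace $\phi\equiv1$. ∎

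### 4.3 Violation of censorship for ω < −3/2

Put

$$n=\sqrt{-(2\omega+3)},\qquad\chi=\phi^{-1/2},\qquad w=\sqrt{4\pi}\,\Phi/n-\sqrt\phi .$$

Then

$$H=n^2(\chi^2dw^2-2\,dw\,d\chi),\qquad g_J=\chi^2g .$$

The target metric extends smoothly and nondegenerately to the whole $(w,\chi)$ plane. Thus the Einstein-frame solution can cross $\chi=0$, where the Jordan metric breaks down.

The lines $w=\text{const}$ are null geodesics with affine parameter $\chi$. Composing such a geodesic with a free wave gives a wave map with zero stress tensor, a classical way of generating solutions [17].

*Proof of Theorem 2.* Choose a smooth $f$ that is positive on $(0,\infty)$, with $f(v)=v$ outside $(1,3)$ and $f(2)=1/2$. On $0\le u\le3/4$, the fields

$$r=v-u,\qquad m=0,\qquad w=-1,\qquad\chi=\frac{f(v)-u}{v-u}$$

solve the extended system. Their initial datum has $\chi>0$ and belongs to $\mathcal D^\alpha$. We have $\chi=1$ for $v\le1$ and for $v\ge3$, while $\chi(3/4,2)<0$.

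*Stability.* By Lemma A, all nearby data have nearby solutions on $D(3/4,3)$. We extend them to $[0,3/4]\times[3,\infty)$, using Euclidean norms in the coordinates $X=(w,\chi)$.

Let $\epsilon$ bound $\|Y(0,\cdot)\|_{L^2(3,\infty)}$ and the deviation from the trivial solution on $v=3$. It tends to zero with the size of the perturbation. As a bootstrap assumption, suppose that

$$|\bar Y|+|m|+|r_v-1|+|r_u+1|+|X-(-1,1)|\le\sqrt\epsilon .$$

Then $r$ is comparable to $v$. Equation (1) reads

$$\partial_uY=-\frac{r_v\bar Y+\Gamma(\bar Y,Y)}r,\qquad\partial_v\bar Y=-\frac{r_uY+\Gamma(Y,\bar Y)}r .$$

With $B(u)=\sup_v|\bar Y(u,v)|$, it gives

$$|Y(u,v)|\le C|Y(0,v)|+\frac Cv\int_0^uB,\qquad B(u)\le\epsilon+C\int_3^\infty\frac{|Y|}v\,dv\le C\epsilon+C\int_0^uB .$$

Hence $B\le C\epsilon$ and $\|Y(u,\cdot)\|_{L^2}\le C\epsilon$.

Integrating $X_v=Y/r$ and the equation for $m_v$ gives $|X-(-1,1)|+|m|\le C\epsilon$. Then $k=O(\epsilon/v)$, and (1) gives $|r_v-1|+|r_u+1|\le C\epsilon$. For small $\epsilon$ this improves the bootstrap assumption. Since $Y$ is locally bounded, Lemma A continues the solution to the whole strip.

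*The singularity.* For all nearby data, $\chi>1/2$ when $v\le1$ or $v\ge3$, and $\chi(3/4,2)<0$. Let $u_0\in(0,3/4)$ be the first retarded time at which $\chi$ vanishes. The Brans-Dicke solution is regular for $u<u_0$, and each such cone reaches infinity.

The Jordan radius is $r_J=\chi r$. Its minimum over $1\le v\le3$ tends to zero as $u\to u_0$, while its values at the endpoints stay bounded below. So for $u$ close to $u_0$, the minimum is attained at an interior sphere, where $\partial_vr_J=0$.

For smooth data, the sectional curvature of the plane tangent to this sphere is

$$\frac{1-g_J(\nabla r_J,\nabla r_J)}{r_J^2}=\frac1{r_J^2}\longrightarrow\infty .$$

By spherical symmetry, this is an eigenvalue of the Riemann operator on bivectors. So the trace of one of the first six powers of that operator is unbounded.

*The Cauchy horizon.* Every point with $u\ge u_0$ and $v\ge3$ has a zero of $\chi$ in its causal past. Hence the Jordan-frame development in $v\ge3$ is exactly $\{u<u_0\}$. The fields extend regularly across $u=u_0$ there, so this boundary is a Cauchy horizon.

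The Jordan affine parameter along ingoing rays is proportional to $\int\chi^2\kappa|r_u|\,du$, and the integrand is close to $1$. The affine lengths are therefore bounded as $V\to\infty$, and the datum is not censored.

Finally, adding a small pulse of $\Phi$ in $v>3$ to the reference datum gives positive mass, by (7). ∎

## 5 Conclusion

### 5.1 Summary of results

In the spaces $\mathcal D^\alpha$ with $\alpha$ small, the sign of $2\omega+3$ decides weak cosmic censorship.

- **(A)** For $\omega>-3/2$, the field space is complete and Riemannian. A first central singularity formed from smooth data has power-law blueshift, and an arbitrarily small pulse of matter produces a black hole. Generic data are censored.
- **(B)** For $\omega<-3/2$, the field space is Lorentzian and incomplete. The fields can reach its boundary $\phi=\infty$ in finite time, and this produces stable naked singularities.

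### 5.2 Discussion

The proof of Theorem 1 uses only that $H$ is a complete Riemannian metric on a Euclidean space with bounded curvature. Its Einstein-frame conclusions therefore hold for every such spherically symmetric sigma model, including the axion-dilaton system.

Three limitations should be noted. First, genericity and stability are both meant within spherical symmetry. Second, the exponent $\beta$ is small, and we make no claim about density in $C^\infty$. Third, Theorem 2 establishes the causal structure reported in [2], but its data have nonconstant $\phi$ on the initial cone. It does not certify the particular numerical runs of that paper.

## Appendix A. Local theory

**Lemma A.** *Let $H$ be a smooth metric of either signature, and let $0<\alpha<1$.*

*(i) Data $Z_0=(r,rX)\in C^{1,\alpha}$ on an outgoing cone from the center, with $r_v>0$, have a unique untrapped solution on a triangle of size $\ell$. Here $\ell$ depends only on $\|Z_0\|_{C^{1,\alpha}}$ and a lower bound for $r_v$.*

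*(ii) Away from the center, the characteristic problem is uniquely solvable near its two initial sides. The solution continues while $r,\kappa,|r_u|$ are bounded above and below and $X,\partial X,r_v$ are bounded.*

*(iii) Smooth data give smooth solutions. Existence on a given $D(U,V)$ is an open condition on the data, and the solution depends continuously on them.*

*Proof.* (i) Put $Z=(r,rX)$ and $z=v-u$. Equation (1), with $Z=0$ on $z=0$, becomes

$$Z(u,v)=Z_0(v)-Z_0(u)+\int_0^u\!\!\int_u^v\mathcal N\,dv'du',\tag{15}$$

$$\mathcal N=\frac1r\big(kr_ur_v,\ kr_ur_vX-\Gamma(\bar Y,Y)\big).$$

Here $k$ is obtained from (7):

$$\mu=\frac{e^{-\mathcal I}}r\int_u^ve^{\mathcal I}|\theta|^2r_v\,dv',\qquad\mathcal I=\int_u^v|\theta|^2\frac{r_v}r\,dv' .$$

If $Z\in C^{1,\alpha}$, then $Z/z=\int_0^1Z_v(u,u+\tau z)\,d\tau$ is in $C^\alpha$. Hence $X$, $Y=(rX)_v-r_vX$ and $\bar Y=(rX)_u-r_uX$ are in $C^\alpha$. The last two vanish on $z=0$.

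Let $\mathcal A$ be the space of functions $q$ satisfying

$$|q|\le Cz^{2\alpha},\qquad|q(p)-q(p')|\le C\max(z,z')^\alpha|p-p'|^\alpha,$$

normed by the best constant. It contains products of two $C^\alpha$ functions that vanish on $z=0$. It is preserved by multiplication by $C^\alpha$ functions. It is also preserved by the maps $q\mapsto\int_0^1q(u,u+\tau z)\tau^j\,d\tau$ for $j\ge-1$. Therefore $\mathcal I,\mu,k\in\mathcal A$, and $Z\mapsto z\mathcal N$ is Lipschitz from bounded subsets of $C^{1,\alpha}$, with $r_v$ bounded below, to $\mathcal A$.

The first derivatives of the double integral in (15) are integrals of $\mathcal N$ along null segments. To estimate an increment of size $h$, split these integrals at $z=4h$. For $z\le4h$, use $|\mathcal N|\lesssim z^{2\alpha-1}$. For $z\ge4h$, the increment of $\mathcal N$ is $O(h^\alpha z^{\alpha-1})$. Moving an endpoint contributes $O(\ell^\alpha h^\alpha)$.

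Thus the double integral has $C^{1,\alpha}$ norm at most $C\ell^\alpha\|z\mathcal N\|_{\mathcal A}$. For small $\ell$, the map (15) is a contraction, and its fixed point depends continuously on $Z_0$.

For higher regularity, the averaging formula shows that if $q\in C^j$ vanishes on $z=0$, then $\partial^{j-1}(q/z)$ and $z\,\partial^j(q/z)$ are bounded by $\|q\|_{C^j}$. Each term of $z\mathcal N$ contains two factors that vanish on $z=0$. The Leibniz rule therefore gives

$$|\partial^j\mathcal N|\le C_jz^{\alpha-1}\big(1+\|Z\|_{C^{j+1}}\big).$$

The norm is taken over the past of the point. The constant $C_j$ depends on the $C^{1,\alpha}$ norm if $j=1$, and on the $C^j$ norm if $j\ge2$. Since $z^{\alpha-1}$ is integrable, Gronwall's inequality bounds the iterates in every $C^{j+1}$ when the data are smooth.

(ii) Away from the center, use the system

$$r_{uv}=\frac{(\kappa-r_v)r_u}r,\qquad\partial_u\log\kappa=\frac{r|X_u|^2}{r_u},\qquad X_{uv}=-\frac{r_uX_v+r_vX_u}r-\Gamma(X_u,X_v).$$

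It remains regular at $r_v=0$. Ordinary Picard iteration on small rectangles solves it with $r,X\in C^{1,\alpha}$ and $\kappa\in C^\alpha$, depending continuously on the data.

Along each initial side, the transversal derivatives obey linear ordinary differential equations. So the solution exists near the whole of both sides. Under the stated bounds, Hölder seminorms and higher derivatives obey linear Gronwall inequalities, which gives continuation.

In both (i) and (ii), the Bianchi identities give the angular Einstein equation and propagate the remaining constraint, from the center or from the initial side.

(iii) Given a solution on $D(U,V)$, divide the domain into finitely many thin strips in $u$. Cover each strip by the lower half of a small central triangle and by rectangles away from the center. Apply (i) and (ii) successively.

In particular, solutions with data in $\mathcal D^\alpha$ are local limits of smooth solutions. They therefore satisfy the integrated forms of (1)–(3) used in the text. ∎
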